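\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\sig}{\sigma}
\newcommand{\ot}{\otimes}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\rad}{rad}
\newtheorem{lem}{Lemma}
\newtheorem{T}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}{Definition}

\begin{document}

\title[Braid Group Representations]{Representations of Exponential Dimension
of the Braid Group on $n$ Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For $n\ge 10$ the irreducible complex representations of the braid group $B_n$
are known up to dimension $n+1$. Formanek \cite{F} treated dimension at most
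$n-1$. Sysoeva treated dimension $n$ (\cite{S1}, see also \cite{FLSV}) and showed
that dimension $n+1$ does not occur \cite{S2}. Larsen and Rowell \cite{LR}
restricted the degrees of unitary representations of dimension linear in $n$, and
the finite images of representations of dimension exponential in $n$. As they
point out, braided fusion categories supply many representations of exponential
dimension.

In this paper we prove a converse: every representation of exponential dimension
is built from braided tensor categories of finite type. We are given one
representation of one group $B_n$, not a compatible sequence for all $n$. We do
not assume unitarity, semisimplicity or finite image, and the ground field $k$ is
any algebraically closed field.

We begin with the representations that appear in the answer. Tensor categories
are as in \cite{EGNO}: abelian and rigid, but not necessarily semisimple. An
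abelian category is \emph{finite} if it is equivalent to the category of
finite-dimensional modules over a finite-dimensional algebra. We write $X^n$ for
$X^{\ot n}$.

\begin{defi}
An {\bf anyon of depth at most $m$} is a pair $(\cC,X)$ with the following
properties. The category $\cC=\bigoplus_{d\in\Z}\cC_d$ is a $\Z$-graded braided
tensor category with every $\cC_d$ finite. The object $X\in\cC_1$ is simple and
projective. For all $n\ge m$, the object $X^n$ is a projective generator of
$\cC_n$, and the map $kB_n\to\End(X^n)$ is onto.

For such $n$, the representations $\Hom(Y,X^n)$ of $B_n$, with $Y\in\cC_n$
simple, are called {\bf anyonic}.
\end{defi}

Since $X^n$ is also injective, these are exactly the simple
$\End(X^n)$-modules. For homogeneous $M$ put $|M|=\FP(M\ot M^*)^{1/2}$, using
Frobenius--Perron dimension in $\cC_0$. If $M$ and $N$ have the same degree, then
$|M||N|=\FP(M\ot N^*)$. So $|\cdot|$ is additive in each degree. It is also
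multiplicative and bounds the length. An anyonic representation of $B_n$
therefore has dimension at most $|X|^n$.

One-dimensional representations come from graded vector spaces. A simple object
of a braided fusion category, placed in degree $1$, gives an anyon if braids span
the endomorphisms of its large powers. For example, let $q\in\C$ be a root of
unity of order $h\ge3$. The Temperley--Lieb algebra is generated by idempotents
$e_i$ with $e_ie_{i\pm1}e_i=q(1+q)^{-2}e_i$ and $e_ie_j=e_je_i$ for $|i-j|\ge2$.
The simple modules of its quotient by the radical of the Jones trace, with
$\sig_i$ acting as $1-(1+q)e_i$, are the \emph{Jones representations of order
$h$} \cite{J,GHJ}. Here $|X|=2\cos(\pi/h)$, and $h=3$ gives one-dimensional
representations.

\begin{T}\label{T:main}
For all $D>1$ and $\epsilon>0$ there is $\delta>0$ with the following property.
Let $V\ne0$ be a representation of $B_n$ with $\dim V\le D^n$. Then there are $m$
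with $\delta n\le m\le n$ and an anyon $(\cC,X)$ of depth at most $m$, with
$|X|\le D+\epsilon$, such that every element of $kB_m$ that kills $V$ kills
$X^m$. In particular, all the anyonic representations $\Hom(Y,X^m)$ are
composition factors of $V|B_m$.
\end{T}

\begin{cor}\label{cor:young}
For all $D>1$ and $0<\epsilon<1$ there is $t_0$ with the following property. If
$0<\dim V\le D^n$, then $V|B_{m_1}\times\dots\times B_{m_t}$ has a composition
factor $W_1\boxtimes\dots\boxtimes W_t$ with every $W_i$ anyonic, for some
$t\le t_0$ and some $m_1+\dots+m_t\ge(1-\epsilon)n$.
\end{cor}

For complex representations of the symmetric group, the $W_i$ correspond to the
long rows and columns of the Young diagram. That case also shows that one cannot
expect $m=n$ in general (see the end of Section 3). The obstruction is that some
composition factors on fewer strings satisfy more relations than $V$ does.
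Without this obstruction we identify $V$ itself, in a much larger range of
dimensions.

\begin{defi}
A representation $V$ of $B_n$ is {\bf $\ell$-homogeneous} if, for each
$m\le n-\ell$, every composition factor of $V|B_{m+\ell}$ has the same
annihilator in $kB_m$ as $V$.
\end{defi}

\begin{T}\label{T:hom}
Let $0<\alpha<1/2$, let $n$ be large in terms of $\alpha$, and let
$1\le\ell\le(1-2\alpha)n/5$. Then every $\ell$-homogeneous irreducible
representation of $B_n$ of dimension at most $n^{\alpha n}$ is anyonic.
Conversely, the representations of an anyon of depth at most $\ell$ are
$\ell$-homogeneous.
\end{T}

In two cases the anyon of Theorem \ref{T:main} can be determined.

\begin{T}\label{T:explicit}
For every $D>1$ there is $\delta>0$ such that, if $0<\dim V\le D^n$, then for some
$m\ge\delta n$ the restriction $V|B_m$ has a composition factor $W$ with the
following properties.

{\rm(a)} If $\sig_1$ is diagonalizable on $V$ and no ratio of two distinct
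eigenvalues is a root of unity, then $W$ is one-dimensional.

{\rm(b)} If $k=\C$ and $D<2$, then $W$ is the tensor product of a one-dimensional
representation and a Jones representation of order $h$, where
$2\cos(\pi/h)\le D$.
\end{T}

Thus Jones's discrete series appears without any positivity assumption. We do not
list the anyons with $|X|\ge2$, and we do not determine all the ways in which the
blocks of Corollary \ref{cor:young} can be glued together.

The proofs turn on one more notion. Put $\sig=\sig_1$, and let $\phi$ be the
shift $\sig_i\mapsto\sig_{i+1}$.

\begin{defi}
Let $2\le L<N\le\infty$. A representation of $B_N$ is {\bf $L$-absorbing} if it
satisfies relations
\begin{equation}\label{absorb}
\sum_i\phi(a_i)\,\sig\,\phi(b_i)=1,\qquad
\sum_{j=1}^K\phi(u_j)\,\sig^{-1}\phi(v_j)=1
\end{equation}
for some $a_i,b_i,u_j,v_j\in kB_L$.
\end{defi}

As in \cite{F} and \cite{S1}, the argument has a structural part and a counting
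part, and absorption takes the place of small corank. In the first part we show
that an $L$-absorbing representation on at least $4L+2$ strings extends to
infinitely many strings, and we build a category from the extension. In the
second part we show that a bound on the dimension forces an absorbing composition
factor on many strings.

{\bf Sources of ideas.} Etingof and Penneys \cite{EP} used a linear dependence
among the $r!$ permutation braids to prove rigidity in a given braided category.
Lemma \ref{lem:dich} uses their idea and their double coset computation. Theorem
\ref{T:ext} is modelled on Jones's basic construction \cite{J}. The bimodules and
the braiding in Theorem \ref{T:cat} follow the theory of superselection sectors
\cite{DHR,Lo,CJ}, and Step 4 of that proof adapts the argument for
\cite[Theorem 2]{KMMZ}. The proof of Theorem \ref{T:explicit}(a) is a graded form
of Vafa's determinant argument, as in \cite{E}. Simple quotients of the group
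algebra of the infinite symmetric group were found in \cite{FL,BK,C}, and
\cite{C} relates them to symmetric tensor categories.

\section{Proof of Theorem \ref{T:main}}

The structural part consists of Theorems \ref{T:ext} and \ref{T:cat}. The counting
part consists of Lemmas \ref{lem:dich} and \ref{lem:desc}.

The groups $B_0$ and $B_1$ are trivial, and $B_\infty=\bigcup B_n$.
Representations of $B_N$ are finite-dimensional unless $N=\infty$. For a
representation $V$ of $B_N$ and $j\le N$, let $A_j=A_j(V)$ be the image of $kB_j$
in $\End(V)$. Put $c_1=1$ and $c_j=\sig_{j-1}\cdots\sig_1$. The braid relations
give
\begin{equation}\label{shift}
c_{j+1}=\sig_jc_j=\phi(c_j)\sig,\qquad
xc_{j+1}=c_{j+1}\phi(x)\quad(x\in kB_j).
\end{equation}
So $\phi$ induces an injective homomorphism $A_j\to A_{j+1}$ for $j<N$.

The key point is that the relations (\ref{absorb}) allow us to close up a string.

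\begin{lem}\label{lem:E}
Let $V$ be an $L$-absorbing representation of $B_N$, where $4L+2\le N\le\infty$,
and put $s=N-2L$. There is a linear map $E:A_s\to A_{s-1}$ such that the following
hold for $y\in A_s$ and $x,z\in A_{s-1}$.

{\rm(a)} $E(\sig)=1$ and $E(\phi(x)y\phi(z))=xE(y)z$. Also, $E(y)$ lies in the
ideal of $A_N$ generated by $y$.

{\rm(b)} $y=\sum_ju_j\,\phi(E(v_jy))=\sum_j\phi(E(yu_j))\,v_j$.

{\rm(c)} The $K\times K$ matrix $\psi(y)=(E(v_iyu_j))_{i,j}$ is multiplicative in
$y$. With $p=\psi(1)$, we have
$\psi(\sig_j^{\pm1})=\sig_{j-1}^{\pm1}p=p\sig_{j-1}^{\pm1}$ for $L<j<s$.

{\rm(d)} $E(A_{n+1})\subset A_n$ for $2L\le n<s$.
\end{lem}

\begin{proof}
Put $h=N-L$, and let $1\le n\le h$ be finite. Apply $\phi^{n-1}$ to the first
relation in (\ref{absorb}). Since $\phi^n(A_L)$ commutes with $A_n$, we get
\begin{equation}\label{markov}
xz=\sum_i\phi^n(a_i)\,x\sig_nz\,\phi^n(b_i)\qquad(x,z\in A_n).
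\end{equation}
Let $M_t$ be the linear span of $\phi(A_t)\sig\phi(A_t)$. For $g\in A_n$ take
$x=gc_n^{-1}$ and $z=c_n$. By (\ref{shift}),
$x\sig_nz=\phi(c_n)\sig\phi(gc_n^{-1})$. Hence $A_n\subset M_{n+L-1}$.

For finite $t\le h$ and $y\in M_t$ define
$$E(y)=\sum_i\phi^t(a_i)\,c_{t+1}yc_{t+1}^{-1}\,\phi^t(b_i).$$
By (\ref{shift}) we have $c_tc_{t+1}\sig=c_{t+1}^2$, that is,
$c_{t+1}\sig c_{t+1}^{-1}=c_t^{-1}\sig_tc_t$. So (\ref{markov}) gives
$$E(\phi(x)\sig\phi(z))=xz\qquad(x,z\in A_t).$$
Thus $E$ does not depend on $t$. It is a map of $A_h$-bimodules $M_h\to A_h$, and
$E(A_n)\subset A_{n+L-1}$ for $1\le n\le s$. This gives (a).

Let $y\in A_s\subset M_{h-1}$, and write $y=\sum\phi(x)\sig\phi(z)$ with
$x,z\in A_{h-1}$. The braid relation gives
$$\sig^{\mp1}\phi(y)\sig^{\pm1}
=\sum\phi\bigl(\phi(x)\sig^{\pm1}\bigr)\,\sig\,
\phi\bigl(\sig^{\mp1}\phi(z)\bigr)\in M_h,$$
so $E(\sig^{\mp1}\phi(y)\sig^{\pm1})=\phi(E(y))$. Now multiply the second relation
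in (\ref{absorb}) by $\phi(y)\sig$ on the right, or by $\sig\phi(y)$ on the left,
and apply $E$. The results are the two formulas in (b).

By (b), $yu_j=\sum_lu_l\phi(\psi(y)_{lj})$. Multiplying on the left by $v_iy'$ and
applying $E$ gives $\psi(y'y)=\psi(y')\psi(y)$. For $j>L$ the element
$\sig_j=\phi(\sig_{j-1})$ commutes with $A_L$. This proves (c).

Since $E(A_{L+1})\subset A_{2L}$, the matrices $p$ and $\psi(\sig_j^{\pm1})$,
$j\le L$, have entries in $A_{2L}$. By (c), $\psi(y)$ has entries in $A_n$ if
$y\in A_{n+1}$ and $2L\le n<s$. Also (b) gives $1=\sum_ju_j\phi(E(v_j))$.
Multiplying by $y$ on the left and applying $E$, we find
$$E(y)=\sum_{i,j}E(u_i)\psi(y)_{ij}E(v_j)\in A_n.$$
This proves (d), and in particular $E(A_s)\subset A_{s-1}$.
\end{proof}

\begin{T}\label{T:ext}
Let $V$ be an $L$-absorbing representation of $B_N$, where $4L+2\le N<\infty$.
Then $V$ is a $B_N$-submodule of a representation $\widehat V$ of $B_\infty$ with
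all $A_j(\widehat V)$ finite-dimensional, such that $V$ and $\widehat V$ have the
same annihilator in $kB_{N-L+1}$. In particular, $\widehat V$ is $L$-absorbing.
\end{T}

\begin{proof}
We keep the notation of Lemma \ref{lem:E}; note that $s\ge2L+2$. Let $I$ be the
annihilator of $V$ in $kB_s$. Let $U$ be any representation of $B_n$, $n\ge N$,
which is killed by $I$. Then $A_s$ acts on $U$. We construct a representation
$U^+$ of $B_{n+1}$.

Put $U^+=pU^K$. Let $\sig_j$ act by $\psi(\sig_j)$ for $j<s$, and by $\sig_{j-1}$
on each coordinate for $L<j\le n$. By Lemma \ref{lem:E}(c) the two rules agree
where both apply. If $j\ge s$, then $\sig_{j-1}$ commutes with $A_{2L}$, hence
with $p$ and with $\psi(\sig_i)$ for $i\le L$. So all the operators preserve $U^+$
and are invertible on it. The braid relation between $\sig_i$ and $\sig_j$ holds
for $i,j<s$ because $\psi$ is multiplicative, and for $i,j>L$ because it holds in
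$U$. The remaining case, $i\le L$ and $j\ge s$, was just checked.

Let $e$ be the column $(E(v_j))_j$; its entries lie in $A_{2L}$. From
$\sum u_j\phi(e_j)=1$ and Lemma \ref{lem:E}(a) we get
$$\sum_jE(\sig u_j)e_j=1,\qquad \psi(\phi(x))\,e=e\,x\quad(x\in A_{s-1}).$$
So $w\mapsto ew$ is an injection $U\to U^+$. It intertwines $\sig_j$ with
$\sig_{j+1}$: for $j+1<s$ by the second formula, and for $j+1\ge s$ because
$\sig_j$ commutes with $A_{2L}$. By (\ref{shift}), $w\mapsto c_{n+1}ew$ is an
embedding of $B_n$-modules.

Let $j\le n-L+1$ and $x\in kB_j$. Then $\phi^L(x)$ acts on $U^+\subset U^K$ as
$\phi^{L-1}(x)$ acts on each coordinate. These shifts are conjugate to $x$ by
elements of $B_{n+1}$ and $B_n$ respectively. So if $x$ kills $U$, it kills $U^+$.
Hence $U$ and $U^+$ have the same annihilator in $kB_{n-L+1}$. In particular $I$
kills $U^+$, and the construction can be repeated.

Let $\widehat V$ be the union of $V\subset V^+\subset V^{++}\subset\cdots$. The
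annihilator in $kB_j$ does not change after the term with $\max(N,j+L-1)$ strings.
This proves both assertions.
\end{proof}

\begin{lem}\label{lem:inf}
Let $A=\bigcup A_n$ be the algebra of an $L$-absorbing representation of
$B_\infty$.

{\rm(a)} If $J$ is an ideal of $A$ and $J\cap A_{2L}=0$, then $J=0$.

{\rm(b)} For $n\ge2L$, the centralizer of $\phi^n(A)$ in $A$ is $A_n$.
\end{lem}

\begin{proof}
(a) Suppose that $J\cap A_t=0$, where $t\ge2L$, and let $y\in J\cap A_{t+1}$. By
Lemma \ref{lem:E}(a),(d), all $E(v_jy)$ lie in $J\cap A_t$. So $y=0$ by Lemma
\ref{lem:E}(b).

(b) Clearly $A_n$ commutes with $\phi^n(A)$. Suppose that $x\in A_{t+1}$ commutes
with $\phi^n(A)$, where $t\ge n$. Then $x$ commutes with $\sig_{t+1}$, so
$\phi(x)=c_{t+2}^{-1}xc_{t+2}=c_{t+1}^{-1}xc_{t+1}\in A_{t+1}$. Hence
$x=E(\phi(x)\sig)\in A_t$. Repeating this gives $x\in A_n$.
\end{proof}

\begin{T}\label{T:cat}
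Let $A$ be as in Lemma \ref{lem:inf}. Suppose that $A$ is simple and that every
$A_n$ is finite-dimensional. Then there is an anyon $(\cC,X)$ of depth at most
$2L$ such that $kB_n\to\End(X^n)$ and $kB_n\to A_n$ have the same kernel for all
$n$. Moreover,
\begin{equation}\label{growth}
|X|^{2(n-L+1)}\le\dim A_n\le|X|^{2n}\qquad(n\ge L).
\end{equation}
\end{T}

\begin{proof}
{\it Step 1: bimodules.} Let $\cL_d$ be the category of $A$-bimodules in which
every element $m$ satisfies $\sig_jm=m\sig_{j+d}$ for all large $j$. It is closed
under submodules, quotients and direct sums. The formal direct sum
$\cL=\bigoplus_d\cL_d$ is a graded monoidal category under $\ot=\ot_A$. Its tensor
product is right exact, and its unit $\one=A$ is simple.

A subscript will denote a twisted action. Put $X={}_\phi A\in\cL_1$ and
$X^*=A_\phi\in\cL_{-1}$. Since $X\ot M={}_\phi M$, the functor $X\ot-$ is exact
and faithful. We have $X\ot X^*={}_\phi A_\phi$ and $X^*\ot X=A\ot_{\phi(A)}A$. The
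map $\phi:\one\to X\ot X^*$ and the multiplication $\pi:X^*\ot X\to\one$ form a
duality. By Lemma \ref{lem:E}(a),(b), the maps $E:X\ot X^*\to\one$ and
$1\mapsto\sum u_j\ot v_j$ form a duality on the other side. So every \emph{word},
that is, every tensor product of copies of $X$ and $X^*$, has a two-sided dual.

The algebra $\End(X^n)$ is the centralizer of $\phi^n(A)$, acting by left
multiplication. Under this identification $1_X\ot f=f$ and $f\ot1_X=\phi(f)$. By
Lemma \ref{lem:inf}(b), $\End(X^n)$ is finite-dimensional, and it equals $A_n$ for
$n\ge2L$.

Fix $d$. For $n\ge\max(0,-d)$, the word $G_n=(X^*)^n\ot X^{n+d}$ is the bimodule
with one generator $\xi$ and relations $\sig_j\xi=\xi\sig_{j+d}$ for $j>n$. Hence
every object of $\cL_d$ is the cokernel of a map between direct sums of words.

{\it Step 2: the half-braiding.} For $m\in M\in\cL_d$, the element
$\Phi(m)=c_j^{-1}mc_{j+d}$ is the same for all large $j$. We have
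$\Phi(xmy)=\phi(x)\Phi(m)\phi(y)$ by (\ref{shift}), and
$\Phi(m\ot m')=\Phi(m)\ot\Phi(m')$. Therefore
$$\gamma_M:M\ot X\to X\ot M={}_\phi M,\qquad m\ot a\mapsto\Phi(m)a,$$
is natural in $M$, is the identity for $M=\one$, and satisfies
$\gamma_{M\ot M'}=(\gamma_M\ot1)(1\ot\gamma_{M'})$. A family with these properties
is invertible on any object $M$ with a two-sided dual $M^*$: the inverse is the
mate of $\gamma_{M^*}$. By right exactness it is then invertible on all of $\cL$.
The same applies to the mate $X^*\ot M\to M\ot X^*$ of $\gamma_M$. So $X$ and $X^*$
are dual objects of the Drinfeld center of $\cL$, which is braided. In particular,
the letters of a word can be reordered.

The braiding of $X$ with itself is $\gamma_X=\phi(c_j)^{-1}c_{j+1}=\sig$. So the
$i$-th generator of $B_n$ acts on $X^n$ as $\sig_{n-i}\in A_n$. The automorphism
$\sig_i\mapsto\sig_{n-i}$ of $B_n$ is inner, which gives the assertion about
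kernels.

Call a morphism \emph{central} if it is a morphism in the Drinfeld center. If
$f\in\End(X^a)$, then $1_{X^{2L}}\ot f$ is a linear combination of braids, so it
is central. Since $X\ot-$ is faithful, $f$ is central. The braiding and duality of
the center identify the space of morphisms between two words of equal degree with
some $\End(X^a)$. So these spaces are finite-dimensional and consist of central
morphisms.

{\it Step 3: finiteness.} The map $1_X\ot\pi$ is a split epimorphism by the
duality axiom. By naturality of $\gamma$, so is $\pi\ot1_X$. Hence the map
$G_{n+1}\to G_n$, $\xi\mapsto\xi$, splits when $n+d\ge1$. Given an epimorphism
$M\to M'$ and a map $G_n\to M'$, lift the image of $\xi$ to $M$. This lifts the
composite $G_{n'}\to G_n\to M'$ for some $n'\ge n$, and the splitting lifts the
original map. So every word containing the letter $X$ is projective.

The $K$ bimodule maps
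$$X^{L-1}\to X^L\ot X^*={}_{\phi^L}A_\phi,\qquad a\mapsto u_j\phi(a),$$
are jointly onto by Lemma \ref{lem:E}(b). It follows that $G_{n+1}$ is a direct
summand of $G_n^{\oplus K}$ when $n+d\ge L$. For such $n$, then, $G_n$ is a cyclic
projective generator of $\cL_d$ with finite-dimensional endomorphism algebra. So
the finitely generated bimodules in $\cL_d$ form a finite abelian category
$\cC_d$, and $X^d$ is a projective generator of $\cC_d$ for $d\ge L$.

The category $\cC=\bigoplus\cC_d$ is closed under $\ot$. Its projective objects
are summands of sums of words containing both letters. So they have two-sided
duals, and they are closed under duals and tensor products. From now on all
objects are homogeneous and lie in $\cC$.

{\it Step 4: a projective object tensored with any object is projective.} If
$P\ne0$ is projective, then the evaluation $P^*\ot P\to\one$ is onto, because
$\one$ is simple. Hence $P\ot M\ne0$ for $M\ne0$, and every projective $P'$ is a
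summand of $P'\ot P^*\ot P$.

Put $F=X^*\ot X$. It is self-dual, and $F^L$ is a projective generator of $\cC_0$.
So $F^L\ot P$ is a projective generator in its degree, and
$$\Hom(P,F^L\ot S)\cong\Hom(F^L\ot P,S)\ne0$$
for every simple $S$ of that degree. Thus the exact functor $F\ot-$ acts on the
Grothendieck group of each $\cC_d$ by a primitive nonnegative matrix.

Let $0\ne M\in\cC_d$. By the Perron--Frobenius theorem there are $\lambda>0$ and
an additive function $\mu$ on $\cC_d$, positive on nonzero objects, with
$\mu(F\ot N)=\lambda\mu(N)$. Consider the finitely many objects $Q\ot M$, where
$Q\in\cC_0$ is an indecomposable projective. Among them choose $N=Q_0\ot M$, with
projective cover $P\to N$, so that $\kappa=\mu(P)/\mu(N)$ is as small as possible.
Let $H$ be the kernel of $P\to N$.

The object $F^L\ot N$ is a direct sum of objects $Q\ot M$. So the value of $\mu$
on its projective cover is at least $\kappa\lambda^L\mu(N)=\mu(F^L\ot P)$. Hence
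$F^L\ot P\to F^L\ot N$ is a projective cover. It follows that
$Q\ot H\subset\rad(Q\ot P)$ for every projective $Q\in\cC_0$. Taking $Q=P\ot P^*$,
we see that
$$P\ot P^*\ot H\to P\ot P^*\ot P\to P$$
has image in $\rad P$. But if $H\ne0$, then $P^*\ot H\to\one$ is nonzero, hence
onto, and so is the displayed map. Thus $H=0$ and $N$ is projective. For any
projective $P'$, the object $P'\ot M$ is a summand of $P'\ot Q_0^*\ot N$, so it is
projective.

{\it Step 5: $\cC$ is a braided tensor category.} By Step 4, $X\ot-$ sends short
exact sequences to split ones. Since this functor reflects exactness, and
$X\ot N\cong N\ot X$, the tensor product is exact in each variable. Every object
is the cokernel of a map between objects with duals. So it has duals, namely the
kernels of the transposed maps.

Present $M\in\cC$ as the cokernel of a map between sums of projective words. This
map is central, so $M$ inherits a half-braiding. Any morphism in $\cC$ lifts to the
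presentations, so it is central too. In particular, the half-braiding does not
depend on the presentation. It is compatible with tensor products, because a
tensor product of epimorphisms is an epimorphism. This defines a braiding on $\cC$
which extends the braiding of words.

{\it Step 6: $X$ is simple.} Suppose that $0\ne Y\subsetneq X$. Braids preserve the
nonzero subobject $Y^n\subset X^n$. The annihilators of $Y^n$ in $A_n$ form an
increasing chain of proper ideals, so they vanish because $A$ is simple. But for
$n\ge2L$ the object $(X/Y)\ot X^{n-1}$ is nonzero and projective, so it has a
nonzero map to $X^n$. This gives a nonzero element of $\End(X^n)=A_n$ which kills
$Y^n$, a contradiction.

{\it Step 7: growth.} Put $j=n-L+1$. Lemma \ref{lem:E}(b) gives $A=A_L\phi(A)$,
and by iteration $A=A_n\phi^j(A)$. So the maps
$$X^{L-1}\to X^n\ot(X^*)^j={}_{\phi^n}A_{\phi^j},\qquad a\mapsto w\phi^j(a),$$
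with $w$ in a basis of $A_n$, are jointly onto. Hence
$|X|^{n+j}\le|X|^{L-1}\dim A_n$, which is the first inequality in (\ref{growth}).
The second holds because $X^n$ has length at most $|X|^n$.
\end{proof}

We turn to the counting part. Define the set $P_r\subset B_r$ of the $r!$
permutation braids by $P_1=\{1\}$ and
$$P_r=\{c_j\phi(w):1\le j\le r,\ w\in P_{r-1}\}.$$
A representation \emph{satisfies an identity of degree $r$} if a nontrivial linear
combination of $P_r$ kills it. This happens whenever $\dim A_r<r!$. A nonzero
representation satisfies no identity of degree $1$.

\begin{lem}\label{lem:dich}
Let $V$ be a representation of $B_N$ which satisfies an identity of degree
$r\ge2$, and let $\max(2,r-1)\le L<N<\infty$. Then either $V$ is $L$-absorbing, or
some composition factor of $V|B_L$ satisfies an identity of degree $r-1$.
\end{lem}

\begin{proof}
Write the identity as $\sum_jc_j\phi(f_j)=0$, where each $f_j$ is a linear
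combination of $P_{r-1}$. Let $s$ and $t$ be the least and the greatest $j$ for
which $f_j$ is nontrivial. For $i<j\le r$, (\ref{shift}) gives
$$c_i^{-1}c_j=\phi(c_{j-1})\,\sig\,\phi(c_i^{-1}),\qquad
c_j^{-1}c_i=\phi(c_i)\,\sig^{-1}\phi(c_{j-1}^{-1}).$$
Multiply the identity on the left by $c_s^{-1}$ and by $c_t^{-1}$. We find that
$\phi(f_s)$ lies in the span of $\phi(A_L)\sig\phi(A_L)$, and $\phi(f_t)$ lies in
the span of $\phi(A_L)\sig^{-1}\phi(A_L)$. If each of $f_s$ and $f_t$ generates
the unit ideal of $A_L$, we obtain (\ref{absorb}). Otherwise one of them kills a
simple $A_L$-module. That module is a composition factor of the faithful
$A_L$-module $V$.
\end{proof}

\begin{lem}\label{lem:desc}
Let $1<D<d$, and let $V$ be a representation of $B_n$ with $0<\dim V\le D^n$. Then
for some $N\ge(1-\log D/\log d)n$, the restriction $V|B_N$ has a composition
factor $W$ with $\dim A_j(W)\le d^{2j}$ for all $j\le N$.
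\end{lem}

\begin{proof}
Among all $0\le N\le n$ and all composition factors $W$ of $V|B_N$, choose a pair
which minimizes $d^{-N}\dim W$. Then $d^{-N}\le(D/d)^n$, which gives the bound on
$N$. By minimality, every composition factor of $W|B_{N-j}$ has dimension at least
$d^{-j}\dim W$. So $W|B_{N-j}$ has length at most $d^j$, and its endomorphism
algebra has dimension at most $d^{2j}$. That algebra contains
$\phi^{N-j}(A_j(W))\cong A_j(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Put $d=D+\epsilon/2$. Choose $0<\eta\le1/5$ with $d^{1/(1-2\eta)}\le D+\epsilon$,
and choose $r$ with $r!>d^{2r}$. Let $N_0$ and $W_0$ be given by Lemma
\ref{lem:desc}, and put $N_{i+1}=\lfloor\eta N_i\rfloor$. If $n$ exceeds a constant
$n_0(D,\epsilon)$, then $N_r\ge r$. For $n\le n_0$ we take $m=1$, the trivial
anyon, and $\delta\le1/n_0$. So assume that $n>n_0$.

The representation $W_0$ satisfies an identity of degree $r$. Suppose that $W_i$
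is a representation of $B_{N_i}$ with an identity of degree $r-i$. By Lemma
\ref{lem:dich}, either $W_i$ is $N_{i+1}$-absorbing, or $W_i|B_{N_{i+1}}$ has a
composition factor $W_{i+1}$ with an identity of degree $r-i-1$. Degree $1$ is
impossible, so the first case occurs for some $i\le r-2$. Put $N=N_i$ and
$L=N_{i+1}$. Then $N\ge5L\ge4L+2$.

Extend $W_i$ by Theorem \ref{T:ext}, and let $A$ be the quotient of the algebra of
the extension by a maximal ideal. Theorem \ref{T:cat}, applied to the regular
representation of $A$, gives an anyon $(\cC,X)$ of depth at most $2L$. Put
$m=N-L+1$. Then $m\ge2L$, and
$$m\ge N_r\ge(\eta/2)^r(1-\log D/\log d)\,n.$$
The algebra $A_m\cong\End(X^m)$ is a quotient of $A_m(W_i)$, hence of $A_m(W_0)$
and of $A_m(V)$. So the annihilator of $V$ kills $X^m$, and all simple
$A_m$-modules are composition factors of $V|B_m$. Finally, (\ref{growth}) gives
$|X|^{2(m-L+1)}\le d^{2m}$. Since $m-L+1\ge(1-2\eta)m$, we get
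$|X|\le D+\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:young}]
Let $\delta$ be the constant of Theorem \ref{T:main} for the pair
$(D^{1/\epsilon},1)$. Suppose that $W_1\boxtimes\dots\boxtimes W_t\boxtimes V'$ is
a composition factor for $B_{m_1}\times\dots\times B_{m_t}\times B_{n'}$, where
$n'=n-\sum m_i$ and the $W_i$ are anyonic. We start with $t=0$. If $n'>\epsilon n$,
then $\dim V'\le(D^{1/\epsilon})^{n'}$. So $V'$ has an anyonic composition factor
$W_{t+1}$ on $m_{t+1}\ge\delta\epsilon n$ strings. Some composition factor of
$V'|B_{m_{t+1}}\times B_{n'-m_{t+1}}$ then has the form $W_{t+1}\boxtimes V''$. The
process stops after at most $1/(\delta\epsilon)$ steps.
\end{proof}

\section{Proof of Theorem \ref{T:hom}}

Choose $\beta$ with $\alpha<\beta<1/2$ and $1-\alpha/\beta>(1-2\alpha)/2$. Put
$r_0=\lceil3n^{2\beta}\rceil$, so that $r_0!>n^{2\beta r_0}$ and $r_0=o(n)$. Let
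$V$ be irreducible and $\ell$-homogeneous, with $\dim V\le n^{\alpha n}$.

Lemma \ref{lem:desc}, with $D=n^\alpha$ and $d=n^\beta$, gives a composition factor
$W$ on at least $(1-2\alpha)n/2\ge r_0+\ell$ strings which satisfies an identity of
degree $r_0$. The composition factors of $W|B_{r_0+\ell}$ satisfy the same
identity. By homogeneity, so does $V$.

Let $r\le r_0$ be the least degree of an identity of $V$, and put $L=r-1+\ell$. By
homogeneity, no composition factor of $V|B_L$ satisfies an identity of degree
$r-1$. So $V$ is $L$-absorbing by Lemma \ref{lem:dich}. For large $n$ we have
$n\ge4L+2$, and Theorem \ref{T:ext} gives an extension $\widehat V$.

Let $A$ be the algebra of $\widehat V$, and let $J$ be a maximal ideal of $A$.
Since $2L+\ell\le n-L+1$, a simple module over $A_{2L+\ell}/(J\cap A_{2L+\ell})$ is
a composition factor of $V|B_{2L+\ell}$. By homogeneity it is faithful over
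$A_{2L}$. Thus $J\cap A_{2L}=0$, and $J=0$ by Lemma \ref{lem:inf}(a). So $A$ is
simple and Theorem \ref{T:cat} applies. Since $V\subset\widehat V$, it is a simple
module over $A_n\cong\End(X^n)$. Hence $V$ is anyonic.

Conversely, let $(\cC,X)$ have depth at most $\ell$. On $m+\ell$ strings, every
composition factor of one of its representations has the form
$$\Hom(Y,X^{m+\ell})\cong\Hom(Y\ot(X^*)^\ell,X^m)$$
with $Y$ simple. For every simple $S\in\cC_m$ we have
$$\Hom(Y\ot(X^*)^\ell,S)\cong\Hom(S^*\ot Y,X^\ell)\ne0,$$
because $X^\ell$ is an injective cogenerator of $\cC_\ell$. So $Y\ot(X^*)^\ell$ is
a projective generator of $\cC_m$, and the composition factor is faithful over
$\End(X^m)$. Its annihilator in $kB_m$, and therefore that of the whole
representation, is the annihilator of $X^m$. This proves Theorem
\ref{T:hom}.\qed

\medskip
The last computation also shows that the algebra $\bigcup\End(X^n)$ of any anyon
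is simple. The only simple quotients of $\C S_\infty$ are one-dimensional
\cite{FL}. So if $V$ is an irreducible complex representation of $S_n$, the number
$m$ in Theorem \ref{T:main} is at most the length of the longest row or column of
its diagram. For integers $D\ge2$, rectangles with $D$ rows show that
$\delta\le1/D$. In particular, the bound $D^n$ in Theorem \ref{T:main} cannot be
replaced by a superexponential one.

\section{Proof of Theorem \ref{T:explicit}}

If $D<2$, choose $\epsilon$ so that $D+\epsilon<2$ and no number $2\cos(\pi/h)$
lies in $(D,D+\epsilon]$. Otherwise take $\epsilon=1$. The case $m=1$ is trivial.
So let $A$ and $(\cC,X)$ be as in the proof of Theorem \ref{T:main}, and let $W$ be
any simple $A_m$-module. Write $c$ for the braiding of $\cC$, and put
$\omega_{M,N}=c_{N,M}c_{M,N}$. The hexagon axioms give
\begin{equation}\label{hex}
\omega_{M\ot M',N}=(1\ot c_{N,M'})(\omega_{M,N}\ot1)(1\ot c_{M',N}).
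\end{equation}

\begin{proof}[Proof of {\rm(a)}]
The element $\sig\in A$ satisfies the minimal polynomial of $\sig$ on $V$. So it is
enough to show that the ratios of its eigenvalues are roots of unity. For this it
is enough to show that every homomorphism $\nu:k^*\to\mathbb R$ is constant on
these eigenvalues.

For an automorphism $g$ of a homogeneous object $M$, with generalized eigenobjects
$M_z$, put
$$\langle g\rangle=\sum_z\nu(z)|M_z|
=\sum_S|S|\,\nu\bigl(\det(g\mid\Hom(P_S,M))\bigr).$$
Here $S$ runs over the simple objects and $P_S$ is the projective cover of $S$. So
$\langle gg'\rangle=\langle g\rangle+\langle g'\rangle$ and
$\langle g\ot1_N\rangle=\langle1_N\ot g\rangle=|N|\langle g\rangle$. The ratio of
the Drinfeld isomorphisms of the braiding and of its reverse is a natural
automorphism $t$ of the identity functor with
$t_{M\ot N}=(t_M\ot t_N)\omega_{M,N}^2$ \cite[Section 8.9]{EGNO}.

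Put $b(M,N)=\langle\omega_{M,N}\rangle$ and $f(M)=\langle t_M\rangle$. Both are
additive in $M$. For $F=X^*\ot X$, (\ref{hex}) and the formula for $t$ give
\begin{align*}
b(F\ot M,N)&=|F|\,b(M,N)+b(F,N)\,|M|,\\
f(F\ot M)&=|F|\,f(M)+f(F)\,|M|+2b(F,M).
\end{align*}
By Step 4 above, $F$ acts in each degree by a primitive matrix. So its eigenvalue
$|F|$, which has the positive eigenfunction $|\cdot|$, is algebraically simple. The
first formula therefore gives $b(F,N)=0$ for all $N$. The second then shows that
$f$ is proportional to $|\cdot|$ on $\cC_2$. Thus $\nu(t_S)$ is the same for all
simple $S\in\cC_2$. Since $t_X$ is a scalar and $t_{X\ot X}=t_X^2\sig^4$, the
function $\nu$ is constant on the eigenvalues of $\sig$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Here $|X|<2$. If $A$ is commutative, then $A=\C$ and we take $h=3$. So assume that
$A$ is not commutative.

We claim first that $\cC$ is semisimple. If not, then $\one$ is not projective, so
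both composites $\one\to X\ot X^*\to\one$ and $\one\to X^*\ot X\to\one$ vanish. The
duality maps then give an action of the Temperley--Lieb diagram algebra with loop
value $0$ on the alternating word with $2j+1$ letters. The diagram with $j$
adjacent cups and caps acts as a tensor product of nonzero maps, so it is nonzero.
Over $\C$, and on an odd number of strings, this algebra is semisimple \cite{RS}.
So the diagrams with one through string span a full matrix algebra, whose size is
the Catalan number $C_{j+1}$. This matrix algebra acts faithfully, and hence
$C_{j+1}\le|X|^{2j+1}$. That is false for large $j$, which proves the claim. Since
$\one$ occurs once in $X\ot X^*$, it also follows that the scalar $E(1)$ is
nonzero.

Consider the bipartite graph of $X\ot-$ on the simple objects of $\cC_0$ and
$\cC_1$. It is connected, and $|\cdot|$ is a positive eigenvector with eigenvalue
$|X|<2$. So it is a Dynkin diagram of type $A$, $D$ or $E$ \cite{GHJ}. The
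neighbours of $X$ are the summands of $X^*\ot X$. There are two or three of them,
because $\sig$ is not a scalar.

Suppose that there are three. Let $w_0=|X|,w_1,\dots,w_l$ be the values of
$|\cdot|$ along an arm starting at $X$, and put $w_{l+1}=0$. Then
$w_1\le|X|^2-2<w_0$ and $w_{i-1}+w_{i+1}=|X|w_i<2w_i$, so the $w_i$ decrease. But
$w_{l-1}=|X|w_l\ge w_0$. Hence $l=1$ and $w_1=1$. Thus
$X^*\ot X=\one\oplus a\oplus a^2$, where $a$ is invertible of order $3$ and
$a\ot X\cong X$. Since $|X|^2=\dim\End(X^2)=3$, the object $X^2$ is a sum of three
invertible objects, which $a$ permutes transitively.

Now $\omega_{a,X}$ is a scalar $\zeta$, and $\omega_{a,X^*}=\zeta^{-1}$. By
(\ref{hex}), passing from a summand $g$ to $a\ot g$ multiplies the eigenvalue of
$\omega_{X,X}$ by $\zeta$, and that of $\omega_{X,X^*}$ by $\zeta^{-1}$. By
transposition, $\omega_{X,X^*}$ has the same eigenvalue on $a$ and on $a^*=a^2$. So
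$\zeta=1$, and $\sig^2=\omega_{X,X}$ is a scalar. After rescaling $\sig$, the
algebra $A$ is a simple quotient of $\C S_\infty$. By \cite{FL} it is
one-dimensional, a contradiction.

Hence $X^*\ot X=\one\oplus a$ and $X^2=S\oplus T$, with $a$, $S$ and $T$ simple. If
$X\ot T$ is not simple, then $a$ occurs in $T\ot T^*$, so $|T|\ge|X|$. The same
holds for $S$. Since $|S|+|T|=|X|^2<2|X|$, we may assume that $X\ot T$ is simple.

Let $e$ be the projection of $X^2$ onto $T$, and put $e_i=\phi^{i-1}(e)$. Then
$\sig=y(1-(1+q)e)$ for some $y\ne0$ and $q\ne0,-1$. The idempotents $e_1$ and $e_2$
have simple images in $X^3$. So $e_1e_2e_1=\tau e_1$ and $e_2e_1e_2=\tau e_2$ for a
scalar $\tau$. Since $A$ is not commutative, $e_1\ne e_2$, and the braid relation
gives $\tau=q(1+q)^{-2}$. Thus $A$ is a quotient of the Temperley--Lieb algebra.

Put $E_0=E/E(1)$. Then $E_0(e)$ is a scalar, and applying $E_0$ to
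$e_2e_1e_2=\tau e_2$ shows that it is $\tau$. The algebra $A_{n+1}$ is spanned by
$\phi(A_n)$ and $\phi(A_n)e\phi(A_n)$. So $\operatorname{tr}(x)=E_0^n(x)$, for
$x\in A_n$, defines a functional on $A$ with
$$\operatorname{tr}(1)=1,\qquad \operatorname{tr}(\phi(x))=\operatorname{tr}(x),
\qquad\operatorname{tr}(\phi(x)e\phi(z))=\tau\operatorname{tr}(xz).$$
These rules characterize the Jones trace. Since $A$ is simple, it is the quotient of
the Temperley--Lieb algebra by the radical of this trace.

If $q=1$ or $q$ is not a root of unity, the radical is zero \cite{GHJ}. Then
$\dim A_n=C_n$, which contradicts (\ref{growth}). So $q$ has finite order $h\ge3$,
and $(\dim A_n)^{1/n}\to4\cos^2(\pi/h)$ \cite{J,GHJ}. By (\ref{growth}),
$2\cos(\pi/h)=|X|\le D+\epsilon$, and so $2\cos(\pi/h)\le D$. The module $W$ is a
Jones representation of order $h$, tensored with the representation
$\sig_i\mapsto y$.
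\end{proof}

\end{document}
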